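\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Lipschitz Regularity of Homogenized Boundary Data\\ in Stationary Ergodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study second-order elliptic equations in divergence form whose coefficients and Dirichlet data oscillate on the same scale. We show that the homogenized boundary data are Lipschitz functions of the normal, with a constant determined by the dimension and the ellipticity alone. This holds in every stationary ergodic medium, whether periodic, almost periodic or random, and requires no smoothness, symmetry, mixing or Diophantine condition. For smooth coefficients the data are also differentiable off a countable set of normals, and they are $C^1$ if the medium is mixing.

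\medskip

\noindent{\it MSC2020:} 35B27, 35J25, 42B37.

\medskip

\noindent{\it Keywords:} Homogenization; Boundary Layer Tails; Elliptic Measure; Kato Square Root Problem.
\end{abstract}

\section{Introduction}

Let $(\Theta,\bP)$ be a standard probability space on which $\R^d$, $d\ge 2$, acts measurably by maps $\tau_y$. We study the scalar operator
\begin{equation*}
\cL_\e=-\dv\big(A(\tau_{x/\e}\theta)\nabla\big),\qquad \theta\in\Theta,\quad \e>0,
\end{equation*}
where $A$ is a measurable function on $\Theta$ with values in the real $d\times d$ matrices. Our standing hypotheses are the following.
\begin{itemize}
\item Ellipticity: for some $\lambda\in(0,1]$,
\begin{equation}\label{ell}
\xi\cdot A\xi\ge\lambda|\xi|^2\quad\text{and}\quad |A\xi|\le\lambda^{-1}|\xi|\qquad\text{for all }\xi\in\R^d;
\end{equation}
\item Stationarity and ergodicity:
\begin{equation}\label{erg}
\text{each $\tau_y$ preserves $\bP$, and invariant events have probability $0$ or $1$.}
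\end{equation}
\end{itemize}
Periodic media correspond to $\Theta=\T^d$ and $\tau_y\theta=\theta+y$. Almost periodic and random media are also of this form. We are interested in the oscillating Dirichlet problem
\begin{equation}\label{DP}
\cL_\e u_\e=0\quad\text{in }\Omega,\qquad u_\e(x)=f(x,\tau_{x/\e}\theta)\quad\text{on }\partial\Omega,
\end{equation}
which governs the term of order $\e$ in two-scale expansions on bounded domains. Its expected limit is
\begin{equation}\label{DP0}
\cL_0u_0=0\quad\text{in }\Omega,\qquad u_0=\overline f\quad\text{on }\partial\Omega,
\end{equation}
where $\cL_0$ is the homogenized operator. The value $\overline f(x)$ is not the mean of $f(x,\cdot)$. It is produced by a boundary layer, and it depends on the outward normal $n(x)$.

For smooth periodic systems in uniformly convex domains, the convergence of $u_\e$ was proved by G\'erard-Varet and Masmoudi \cite{GM12}, and nearly sharp rates were found in \cite{AKMP,SZ18}. The rates in these papers depend on the regularity of $\overline f$, which was improved in several steps. The gradient of $\overline f$ was shown to lie in $L^p$ for $p<(d-1)/2$ in \cite{GM12}, for $p<2(d-1)/3$ in \cite{AKMP}, and for $p<d-1$ in \cite{SZ18}. Shen and Zhuge \cite{SZ20} then reached every $p<\infty$, which left the endpoint $p=\infty$. A different proof of H\"older continuity is due to Feldman and Zhang \cite{FZ}. All these arguments rely on the arithmetic of the lattice. For random coefficients, boundary layers have been estimated under quantitative ergodicity assumptions \cite{FR,BFJR}. Random data for non-oscillating operators were treated in \cite{FKS}.

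We show here that the regularity of $\overline f$ needs neither arithmetic nor mixing. For $n\in\bS^{d-1}$ let $\bH_n=\{y: y\cdot n<0\}$, and for $\phi\in L^\infty(\Theta)$ consider
\begin{equation}\label{HP}
\cL_1v=0\quad\text{in }\bH_n,\qquad v(y)=\phi(\tau_y\theta)\quad\text{on }\partial\bH_n .
\end{equation}
Solutions with bounded measurable data are understood as integrals against elliptic measure. We call $n$ \emph{ergodic} if the subgroup $\{\tau_y:y\cdot n=0\}$ acts ergodically. In the periodic case this means that $n$ is irrational. In general only countably many $n$ fail to be ergodic \cite{PS}. Indeed, mean-zero functions invariant under two different hyperplanes are orthogonal, and $L^2(\Theta)$ is separable.

Our main result is Theorem \ref{thm1}. Theorem \ref{thm2} translates it to bounded domains.

\begin{theorem}[Lipschitz Regularity]\label{thm1}
Assume (\ref{ell}) and (\ref{erg}). There exist $p>1$ and $C$, depending only on $d$ and $\lambda$, and probability densities $\rho_n$ on $\Theta$ with
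\begin{equation}\label{main}
\|\rho_n\|_{L^p(\Theta)}\le C,\qquad \|\rho_n-\rho_{\widetilde n}\|_{L^p(\Theta)}\le C|n-\widetilde n|\qquad\text{for all }n,\widetilde n\in\bS^{d-1},
\end{equation}
such that the following holds. If $n$ is ergodic and $\phi\in L^\infty(\Theta)$, then almost surely the solution of (\ref{HP}) tends to
\begin{equation}\label{tail}
\mu(n,\phi):=\E[\rho_n\phi]
\end{equation}
as $y\to\infty$ within any cone $\{|y|\le -K\,y\cdot n\}$.
\end{theorem}

\begin{theorem}[Homogenized Data]\label{thm2}
Assume (\ref{ell}) and (\ref{erg}). Let $\Omega$ be a bounded Lipschitz domain whose normal is ergodic a.e., for instance any strictly convex domain. Let $f\in L^\infty(\partial\Omega\times\Theta)$. Then $\E|u_\e(z)-u_0(z)|\to0$ for every $z\in\Omega$, where $u_0$ solves (\ref{DP0}) with $\overline f(x)=\mu(n(x),f(x,\cdot))$. With $p'=p/(p-1)$ and $C=C(d,\lambda)$,
\begin{equation}\label{main2}
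|\overline f(x)-\overline f(y)|\le C\|f(x,\cdot)-f(y,\cdot)\|_{L^{p'}(\Theta)}+C|n(x)-n(y)|\,\|f(y,\cdot)\|_{L^{p'}(\Theta)}.
\end{equation}
In particular, $\overline f\in W^{1,\infty}(\partial\Omega)$ if $\Omega$ is $C^{1,1}$ and $f$ is Lipschitz in $x$.
\end{theorem}

For scalar periodic equations this gives the endpoint $p=\infty$ in the Dirichlet theorem of \cite{SZ20}, now with measurable coefficients and with data that are only measurable in the fast variable. In general media the estimate is quantitative although the hypotheses are not. It holds even though the convergence of $v$ to its tail can be arbitrarily slow \cite{Pr}.

Lipschitz regularity is optimal, since $\mu(\cdot,\phi)$ can have a corner in a smooth periodic medium (Remark \ref{corner}). For smooth coefficients, corners occur only at non-ergodic normals.

\begin{theorem}[Differentiability]\label{thm3}
Assume in addition that each derivative of $y\mapsto A(\tau_y\theta)$ exists and is bounded uniformly in $\theta$. Then for every $\phi\in L^{p'}(\Theta)$ the function $\mu(\cdot,\phi)$ is differentiable at every ergodic normal. If all normals are ergodic, in particular if the medium is mixing, then $\mu(\cdot,\phi)\in C^1(\bS^{d-1})$.
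\end{theorem}

Our proofs use the positivity of solutions throughout. They do not cover systems or the Neumann problem, both of which are included in \cite{SZ20}.

The theorems come from a deterministic estimate, valid for any measurable elliptic matrix on $\R^d$. Given a Lipschitz function $\psi$ on $\R^{d-1}$, consider all the slabs
\[
\Sigma^s=\{s<x_d+\psi(x')<s+1\},\qquad s\in\R.
\]
Let $w^s$ solve the adjoint equation in $\Sigma^s$, with values $0$ on the lower face and $1$ on the upper face. Let $k_\psi(x)$ be the flux of $w^s$ at $x$, where $s$ is chosen so that the lower face passes through $x$. In Section 3 we prove that on every unit ball $B$,
\begin{equation}\label{key}
\|k_\psi-k_{\widetilde\psi}\|_{L^p(B)}\le C\|\nabla\psi-\nabla\widetilde\psi\|_\infty .
\end{equation}
The norm in (\ref{key}) includes an integration over the level $s$. This is essential, because at a single level elliptic measure can be singular \cite{CFK}. In a stationary medium all levels have the same law, so nothing is lost. Theorem \ref{thm1} follows by taking $\psi$ linear and letting the width of the slab tend to infinity.

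To prove (\ref{key}) we differentiate in a direction $\eta$. Hadamard's formula leads to the integral
\begin{equation}\label{intro-int}
\int_{\Sigma^s}\big(V\,A\nabla\eta\cdot\nabla U-U\,A^*\nabla\eta\cdot\nabla V\big),
\end{equation}
where $U=-\partial_sw^s$ and $V$ is the solution whose data is a test function. A direct estimate gives a contribution of order one from each dyadic distance to the boundary. In the periodic theory the large scales are removed by a Diophantine condition, at the price of a small divisor. We show instead that each scale contributes a product of two quantities which are square summable over the scales. Two such quantities come from the gradients of $U$ and $V$. A third measures how far $A$ is from being homogenized at the given scale. For arbitrary $A$, its square summability follows from the solution of the Kato problem \cite{AHLMT,AHMT,AKM}.

Several ingredients have earlier sources. In the periodic case the density $\rho_n$ appears in \cite{MV,Pr,AKMP}, and Moskow \cite{Mo} has characterized it by a cell problem. Treating all parallel half-spaces at once is the idea behind the lifting in \cite{GM12,SZ20}. Estimate (\ref{bil}) below is a version of Dahlberg's bilinear estimate \cite{Da}; see \cite{Ho} for transversally independent coefficients, and \cite{Sh} for its use on integrals like (\ref{intro-int}). The Kato estimate was used to control elliptic measure by Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP}, again for transversally independent coefficients. Massive correctors are a standard tool in stochastic homogenization, see e.g.\ \cite{GO}.

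\section{Correctors for measurable coefficients}

There is no probability in Sections 2 and 3. We let $A=A(x)$ be any measurable matrix on $\R^d$ satisfying (\ref{ell}), and write $\cL=-\dv(A\nabla)$ and $\cL^*=-\dv(A^*\nabla)$. Unless stated otherwise, constants depend only on $d$ and $\lambda$. For a matrix field $\sigma$ we set $(\dv\sigma)_i=\partial_j\sigma_{ij}$. Functions $g_r$ on $\R^d$, indexed by $r\in2^\Z$, form a \emph{Carleson family} if
\begin{equation*}
\sum_{r\le R}\int_{B(x,R)}|g_r|^2\le CR^d\qquad\text{for all }x\in\R^d,\ R>0 .
\end{equation*}

\begin{theorem}\label{kato}
Let $\cM=-\dv(\mathbf B\nabla)$ be a second-order system on $\R^d$ with bounded measurable coefficients satisfying $\operatorname{Re}\,\overline\xi\cdot\mathbf B\xi\ge c|\xi|^2$. Then
\begin{equation}\label{kato-est}
\int_0^\infty\|t(1+t^2\cM)^{-1}\dv G\|_{2}^2\,\frac{dt}t\le C\|G\|_2^2,
\end{equation}
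where $C$ depends only on the dimensions, $c$ and $\|\mathbf B\|_\infty$.
\end{theorem}

\begin{proof}
This is the quadratic form of the Kato square root estimate for systems. See \cite{AHMT,AKM}.
\end{proof}

Fix a measurable vector field $F$ with $|F|\le\lambda^{-1}$. Let $J_r=(1-r^2\Delta)^{-1}$ and define
\begin{equation}\label{corr}
\chi_r=(r^{-2}+\cL)^{-1}\dv F,\qquad q_r=F+A\nabla\chi_r,\qquad b_r=J_rq_r .
\end{equation}
Thus $\dv q_r=r^{-2}\chi_r$. Each of the operators $F\mapsto\chi_r/r$, $F\mapsto\nabla\chi_r$, $J_r$, $r\nabla J_r$ and $r^2\nabla^2J_r$ satisfies the off-diagonal bound
\begin{equation}\label{off}
\|1_ET_r(1_{E'}F)\|_2\le Ce^{-c\dist(E,E')/r}\|1_{E'}F\|_2,
\end{equation}
see \cite[Lemma 2.1]{AHLMT}, and so do their compositions. In particular (\ref{corr}) makes sense for bounded $F$.

\begin{lemma}\label{lem-corr}
For all $r$ and $x$,
\begin{equation}\label{ptw}
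r^{-1}|\chi_r|+|b_r|+r|\nabla b_r|\le C,\qquad \fint_{B(x,r)}\big(|\nabla\chi_r|^2+r^4|\nabla^2b_r|^2\big)\le C .
\end{equation}
The following are Carleson families:
\begin{equation}\label{fam}
r^{-1}\chi_r,\qquad r\nabla b_r,\qquad \nabla J_r\chi_r,\qquad b_{2r}-b_r .
\end{equation}
If $F=Ae_d$, then so is $(\lambda-e_d\cdot b_r)_+$.
\end{lemma}

\begin{proof}
The averaged bound in (\ref{ptw}), and the same bound for $\chi_r/r$, follow from (\ref{off}). By the De Giorgi--Nash estimate, $|\chi_r|\le Cr$, and the oscillation of $\chi_r$ on a ball of radius $\ell\le r$ is at most $Cr(\ell/r)^\alpha$. Caccioppoli's inequality then gives $\fint_{B(x,\ell)}|q_r|\le C(r/\ell)^{1-\alpha}$. The kernels of $J_r$ and $r\nabla J_r$ are bounded by
\[
K_r(x)=Cr^{-1}|x|^{1-d}e^{-c|x|/r},
\]
and summing over dyadic shells gives $K_r*|q_r|\le C$. This proves (\ref{ptw}).

Next take $F\in L^2$, fix $i$ and $j$, and consider the triangular system
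\[
\cM(v_1,v_2)=\big(\cL v_1,\ -\Delta v_2-\lambda^2\partial_j(A\nabla v_1)_i\big).
\]
It satisfies the hypothesis of Theorem \ref{kato} with $c=\lambda/2$, and
\[
(\chi_r,\ \lambda^2r^2\partial_jb_{r,i})=(r^{-2}+\cM)^{-1}(\dv F,\ \lambda^2\partial_jF_i).
\]
By the resolvent identity, $\|(r^{-2}+\cM)^{-1}\dv G\|_2\le2\|(t^{-2}+\cM)^{-1}\dv G\|_2$ for $r\le t\le2r$. Hence (\ref{kato-est}) yields
\[
\sum_r\big(\|r^{-1}\chi_r\|_2^2+\|r\nabla b_r\|_2^2\big)\le C\|F\|_2^2 .
\]
The last two families in (\ref{fam}) obey the same bound. Indeed, $\|\nabla J_r\chi_r\|_2\le r^{-1}\|\chi_r\|_2$, and
\[
b_{2r}-b_r=J_{2r}A\nabla(\chi_{2r}-\chi_r)+3r^2J_{2r}\Delta b_r ,
\]
where $\|\nabla(\chi_{2r}-\chi_r)\|_2\le Cr^{-1}(\|\chi_r\|_2+\|\chi_{2r}\|_2)$ by the energy estimate. For bounded $F$ and a ball $B$ of radius $R$, apply this to $1_{2B}F$. By (\ref{off}), the rest of $F$ contributes at most $C(r/R)R^{d/2}$ to the $L^2(B)$ norm at scale $r\le R$. So (\ref{fam}) are Carleson families.

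Finally let $F=Ae_d$. Then $(e_d+\nabla\chi_r)\cdot q_r\ge\lambda(1+2\partial_d\chi_r)$ and $\nabla\chi_r\cdot q_r=\dv(\chi_rq_r)-r^{-2}\chi_r^2$. Therefore
\[
e_d\cdot q_r\ge\lambda+\dv(2\lambda\chi_re_d-\chi_rq_r).
\]
Since $J_r$ preserves positivity and constants, $\lambda-e_d\cdot b_r\le K_r*g_r$ with $g_r=Cr^{-1}|\chi_r|(1+|\nabla\chi_r|)$. Test the equation for $\chi_r$ with $\zeta^2\chi_r^3$, where $\zeta$ is a cut-off function, and use $|\chi_r|\le Cr$. This gives $\int_B\chi_r^2|\nabla\chi_r|^2\le C\int_{2B}\chi_r^2$ on balls of radius at least $r$. Hence $(g_r)$ is a Carleson family. So is $(K_r*g_r)$, because $|K_r*g_r(x)|^2\le C\int K_1(z)|g_r(x-rz)|^2dz$ and $\int K_1(z)(1+|z|)^d\,dz<\infty$.
\end{proof}

We now glue these correctors in a half-space, using at each point a scale comparable to the distance to the boundary. It matters that the function $\gamma$ below is the same for all levels $s$.

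\begin{lemma}\label{lem-dec}
There is a nonnegative Carleson family $(\gamma_r)$ with the following property. Set $\gamma(x,t)=\gamma_r(x)$ for $r<t\le2r$. For every $s\in\R$, with $t=x_d-s$, there exist functions $\Phi,\Psi$ and skew-symmetric matrices $\sigma,\widetilde\sigma$, of class $H^1$ on bounded subsets of $\{t>0\}$, such that
\begin{gather}
ct\le\Phi\le Ct,\qquad|\Psi|+|\sigma|+|\widetilde\sigma|\le Ct,\label{dec1}\\
|A\nabla\Phi-e_d-\dv\sigma|+|F-A\nabla\Psi-\dv\widetilde\sigma|\le\gamma(x,t).\label{dec2}
\end{gather}
\end{lemma}

\begin{proof}
A superscript $0$ refers to the choice $F=Ae_d$. Let $\sum_r\zeta_r(t)=1$ be a smooth partition of unity on $(0,\infty)$, with $\zeta_r$ supported in $\{r/2<c_0t<2r\}$ and $|\zeta_r'|\le C/t$. For a family $(a_r)$ write $[a]=\sum_r\zeta_r(t)a_r$. By (\ref{ptw}) we may fix $c_0\le1/4$ so small that $|[\chi^0]|\le t/2$.

Let $g_r$ be the sum of the absolute values of all the Carleson families in Lemma \ref{lem-corr}, for both $F$ and $Ae_d$. Let $\gamma_r$ be a large constant times the sum of the $g_{r'}$ with $c_0r/2\le r'\le r$. Each $t$ meets at most two consecutive $\zeta_r$, and $\sum\zeta_r'=0$. Hence
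\begin{equation}\label{slow}
t|\nabla[b]|\le C\min(1,\gamma).
\end{equation}

Put $\sigma_{r,ij}=r^2(\partial_ib_{r,j}-\partial_jb_{r,i})$, so that $|\sigma_r|\le Cr\min(1,g_r)$. From $q_r=b_r-r^2\Delta b_r$ and $r^2\dv b_r=J_r\chi_r$ we get
\[
F+A\nabla\chi_r=b_r+\dv\sigma_r-\nabla J_r\chi_r .
\]
Multiply by $\zeta_r$ and sum. This gives $F+A\nabla[\chi]=[b]+\dv[\sigma]+O(\gamma)$. Set
\[
\beta=e_d\cdot[b],\qquad S=[\sigma]+t\big([b]\otimes e_d-e_d\otimes[b]\big).
\]
Then $S$ is skew-symmetric, $|S|\le Ct$, and by (\ref{slow}),
\begin{equation}\label{dec3}
F+A\nabla[\chi]=\beta e_d+\dv S+O(\gamma).
\end{equation}
For $F=Ae_d$, the last assertion of Lemma \ref{lem-corr} allows us to replace $\beta^0$ by $\max(\beta^0,\lambda)$ in (\ref{dec3}). After this replacement we define
\[
\Phi=\frac{t+[\chi^0]}{\beta^0},\qquad\sigma=\frac{S^0}{\beta^0},\qquad\Psi=\beta\Phi-[\chi],\qquad\widetilde\sigma=S-\beta\sigma .
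\]
Then (\ref{dec1}) is clear, and (\ref{dec2}) follows from (\ref{dec3}) and (\ref{slow}). By (\ref{ptw}), the gradients of these four fields have bounded $L^2$ averages on Whitney cubes. So they are in $H^1$ up to the boundary.
\end{proof}

\begin{lemma}\label{lem-two}
Let $t=x_d-s$, and let $\gamma=\gamma(x,t)$ be as in Lemma \ref{lem-dec}.

\emph{(a)} Let $\varphi$ be Lipschitz with compact support in $\{t\ge0\}$. Suppose that near this support $h$ solves $\cL^*h=0$ and is $C^1$ up to $\{t=0\}$. Then
\begin{equation}\label{bil}
\Big|\int_{t>0}\varphi\,F\cdot\nabla h\Big|\le C\int_{t>0}\big(t|\nabla\varphi|+\gamma|\varphi|\big)|\nabla h| .
\end{equation}

\emph{(b)} Let $Q'\subset\R^{d-1}$ be a cube of side $\ell$, and let $X$ be the center of $D=3Q'\times(s,s+3\ell)$. Suppose that $h\ge1$ solves $\cL^*h=0$ in $D$ and is $C^1$ up to the open lower face. Then
\begin{equation}\label{log}
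\fint_{Q'}\log h(x',s)\,dx'\le C\Big(1+\log h(X)+\ell^{1-d}\int_D\frac{\gamma^2}t\Big).
\end{equation}
\end{lemma}

\begin{proof}
(a) By (\ref{dec1}), $\varphi\Psi$ and $\varphi\widetilde\sigma$ belong to $H^1_0$. The equation gives $\int A\nabla(\varphi\Psi)\cdot\nabla h=0$, and skew-symmetry gives $\int\dv(\varphi\widetilde\sigma)\cdot\nabla h=0$. Subtract both identities from $\int\varphi F\cdot\nabla h$, and use (\ref{dec1}) and (\ref{dec2}).

(b) The function $g=\log h\ge0$ satisfies $\cL^*g=A\nabla g\cdot\nabla g$. Let $\zeta=\zeta_1(x')\zeta_2(t)$ be a cut-off function which equals $1$ for $x'\in Q'$, $t\le\ell$, and vanishes unless $x'\in2Q'$, $t\le2\ell$. Test the equation with $\zeta^2\Phi$, and use (\ref{dec2}) together with $\int\dv(\zeta^2\sigma)\cdot\nabla g=0$. We obtain
\[
c\int t\zeta^2|\nabla g|^2\le\int\zeta^2\partial_dg+C\int\big(t|\nabla\zeta|+\gamma\zeta\big)\zeta|\nabla g| .
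\]
By Cauchy's inequality,
\[
\int_{t=0}\zeta^2g\,dx'+\int g\,\partial_d(\zeta^2)=-\int\zeta^2\partial_dg\le C\ell^{d-1}+C\int_D\frac{\gamma^2}t .
\]
On the support of $\partial_d\zeta$, Harnack's inequality gives $g\le g(X)+C$. This proves (\ref{log}).
\end{proof}

Replacing $A$ by $A^*$ gives the same statements for solutions of $\cL h=0$. When finitely many functions $\gamma$ occur, we replace them by their sum.

\section{Regularity for Dirichlet problems in slabs}

Let $\psi$ be Lipschitz on $\R^{d-1}$, let $H(x)=x_d+\psi(x')$, and let $\Sigma^s=\{s<H<s+1\}$. Let $w^s$ be the bounded solution of
\begin{equation*}
\cL^*w^s=0\ \text{ in }\Sigma^s,\qquad w^s=0\ \text{ on }\{H=s\},\qquad w^s=1\ \text{ on }\{H=s+1\}.
\end{equation*}
Its flux through the lower face is the positive measure $\nu^s$ defined by
\[
\int\varphi\,d\nu^s=-\int_{\Sigma^s}A^*\nabla w^s\cdot\nabla\varphi
\]
for $\varphi\in C_0^\infty(\R^d)$ vanishing near the upper face. This section is devoted to the following result.

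\begin{theorem}\label{thm-slab}
Let $\|\nabla\psi\|_\infty,\|\nabla\widetilde\psi\|_\infty\le M$. There is a function $k_\psi$ on $\R^d$ such that $d\nu^s=k_\psi\,dx'$ on $\{H=s\}$ for a.e.\ $s$. For every unit ball $B$,
\begin{gather}
c\le\|k_\psi\|_{L^1(B)},\qquad\|k_\psi\|_{L^p(B)}\le C,\label{slab1}\\
\|k_\psi-k_{\widetilde\psi}\|_{L^p(B)}\le C\|\nabla\psi-\nabla\widetilde\psi\|_\infty,\label{slab2}
\end{gather}
where $p>1$, $c>0$ and $C$ depend only on $d$, $\lambda$ and $M$.
\end{theorem}

In the four lemmas below, $\psi=0$ and $A$ is smooth with bounded derivatives. No constant depends on the smoothness. We write
\[
k(x',s)=e_d\cdot A^*\nabla w^s(x',s)\approx|\nabla w^s(x',s)|,\qquad U^s=-\partial_sw^s .
\]
The function $U^s$ is the bounded solution of $\cL^*U^s=0$ in $\Sigma^s$ which equals $\partial_dw^s=|\nabla w^s|>0$ on both faces. We define $w_*^s$ and $k_*$ in the same way with $\cL$ in place of $\cL^*$. The Poisson kernels of $\cL$ and $\cL^*$ in $\Sigma^s$ are denoted by $P^s$ and $P_*^s$.

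Each statement below has a counterpart with $\cL$ and $\cL^*$ exchanged. It also has a counterpart at the upper faces, obtained from the reflection $x_d\mapsto-x_d$, $w^s\mapsto1-w^s$, which preserves $U^s$.

Let $r_0=1/8$. By a cube we mean $Q=Q'\times I_Q\subset\R^d$, with sides parallel to the axes and side length $r_Q\le r_0$. We write $k_Q=\fint_Qk$ and $k_{*,Q}=\fint_Qk_*$. For $s\in I_Q$ set
\[
D_Q^s=3Q'\times(s,s+3r_Q),\qquad W_Q^s=Q'\times(s+r_Q,s+2r_Q],
\]
and let $X_Q^s$ be their common center.

We use the classical boundary theory of positive solutions in Lipschitz domains \cite{CFMS,Ke}, which does not require symmetry \cite{KKPT}. It consists of the boundary H\"older estimate, the Carleson estimate and the boundary Harnack principle. The last of these concerns two positive solutions which vanish on the boundary in $B(x,2R)$. It says that the logarithm of their quotient has $C^\alpha$ seminorm at most $CR^{-\alpha}$ in $B(x,R)$. Applied to Green functions, which decay exponentially in a slab, this theory gives three standard facts at each fixed level $s\in I_Q$.

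\begin{itemize}
\item[(F1)] We have $\fint_{Q'}k(x',s)\,dx'\approx w^s(X_Q^s)/r_Q$. On $Q'\times\{s\}$, the $\cL$-elliptic measure of $D_Q^s$ with pole $X_Q^s$ has a density comparable to $k/\int_{Q'}k(x',s)\,dx'$.

\item[(F2)] Let $J$ be the largest integer with $2^Jr_Q\le r_0$. Let $y=(y',s)$, where either $j=0$ and $y'\in Q'$, or $1\le j\le J$ and $y'\in2^jQ'\setminus2^{j-1}Q'$. Then
\[
P_*^s(X_Q^s,y)\le C\,\frac{w^s(X_Q^s)}{w^s(X_{2^jQ}^s)}\cdot\frac{k_*(y)}{\int_{2^jQ'}k_*(x',s)\,dx'} .
\]

\item[(F3)] If $X\in\Sigma^s$, $y\in\partial\Sigma^s$ and $|X-y|\ge r_0/4$, then
\[
P_*^s(X,y)\le Ce^{-c|X-y|}\,w^s(X)\,|\nabla w_*^s(y)| .
\]
\end{itemize}

We begin by comparing different levels.

\begin{lemma}\label{lem-level}
For every cube $Q$ and every $s\in\overline{I_Q}$,
\begin{equation}\label{level}
\fint_{Q'}k(x',s)\,dx'\approx\frac{w^s(X_Q^s)}{r_Q}\approx k_Q .
\end{equation}
Moreover, $k_Q\approx k_{\widetilde Q}$ if $Q\subset\widetilde Q$ and $r_{\widetilde Q}\le2r_Q$, and $k_Q\approx1$ if $r_Q\ge r_0/2$.
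\end{lemma}

\begin{proof}
Let $s'<s$ belong to $\overline{I_Q}$. Put $X_i=X^s_{2^iQ}$ and $\Lambda_i=w^{s'}(X_i)/w^s(X_i)$ for $0\le i\le J$. By (F1) and Harnack's inequality, all the assertions follow once we show that $\Lambda_0\approx1$. Since $w^s\ge c$ on $\{x_d=s'+1\}$, the maximum principle in $\Sigma^s\cap\Sigma^{s'}$ gives
\[
w^s(X)\le w^{s'}(X)\le Cw^s(X)+\int_{y_d=s}P_*^s(X,y)\,w^{s'}(y)\,dy' .
\]
By the boundary H\"older and Carleson estimates, $w^{s'}\le C2^{-j\alpha}w^{s'}(X_j)$ on $2^jQ'\times\{s\}$. We apply (F2) to the cube $2^iQ$, and use (F3) and $w^{s'}\le1$ outside $2^JQ'$. This yields
\[
1\le\Lambda_i\le C+C\sum_{j=i}^J2^{-j\alpha}\Lambda_j .
\]
Fix $i_0$ with $C\sum_{j\ge i_0}2^{-j\alpha}\le1/2$. If $J\ge i_0$, then $\max_{i\ge i_0}\Lambda_i\le2C$, and Harnack's inequality bounds $\Lambda_0$. If $J<i_0$, then $w^s(X_0)\ge c$, and $\Lambda_0$ is again bounded.
\end{proof}

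Next we show that $k$, $k_*$ and $kk_*$ are Muckenhoupt weights in $d$ variables.

\begin{lemma}\label{lem-weight}
There is $\delta\in(0,1)$ such that for every cube $Q$,
\begin{equation}\label{RH}
\fint_Qk^{1+\delta}\le Ck_Q^{1+\delta},\qquad\fint_Qk^{-\delta}\le Ck_Q^{-\delta},\qquad\fint_Q(kk_*)^{1+\delta}\le C(k_Qk_{*,Q})^{1+\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $s\in I_Q$. Let $g$ be smooth and compactly supported in the interior of $Q'\times\{s\}$, with $0\le g\le k_Q/k$. Let $h$ solve $\cL h=0$ in $D_Q^s$ with boundary values $1+g$. By (F1) and (\ref{level}), $h(X_Q^s)\le C$. Apply (\ref{log}) for $\cL$, let $g$ increase to $k_Q/k$, and average over $s\in I_Q$. We obtain
\[
\fint_Q\log\Big(1+\frac{k_Q}k\Big)\le C+\frac C{|Q|}\int_{7Q}\int_0^{3r_Q}\gamma(x,t)^2\,\frac{dt}t\,dx\le C .
\]
Hence
\begin{equation}\label{RJ}
k_Q\le C\exp\fint_Q\log k ,
\end{equation}
and the same holds for $k_*$.

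Let $s_0<s_1$ be the endpoints of $I_Q$, and let $X=X_Q^{s_1}$. Then $\int_{I_Q}U^s(X)\,ds\le w^{s_0}(X)$. By Harnack's inequality and (\ref{level}), it follows that
\begin{equation}\label{Uav}
\fint_{I_Q}U^s(X_Q^s)\,ds\le Ck_Q .
\end{equation}
On the other hand, (F1) and (\ref{level}) for $\cL^*$ give
\[
k_{*,Q}\,U^s(X_Q^s)\ge c\fint_{Q'}(kk_*)(x',s)\,dx'.
\]
Combining this with (\ref{Uav}) and (\ref{RJ}), we find
\[
\fint_Qkk_*\le Ck_Qk_{*,Q}\le C\exp\fint_Q\log(kk_*).
\]
So $k$ and $kk_*$ satisfy the reverse Jensen inequality on all cubes. This is one of the equivalent forms of the $A_\infty$ condition, and (\ref{RH}) follows \cite[Chapter IV]{GR}.
\end{proof}

Let $h=(h^s)$ be a family of nonnegative functions on the slabs $\Sigma^s$. For a dyadic cube $Q$ and $s\in I_Q$ put
\[
N_Qh(s)=\sup_{W_Q^s}h^s,\qquad S_Qh(s)=r_Q\Big(\fint_{W_Q^s}|\nabla h^s|^2\Big)^{1/2}.
\]
For a collection $\cT$ of dyadic cubes, define
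\[
G_\cT h(x)=\sup_{x\in Q\in\cT}N_Qh(x_d)+\Big(\sum_{x\in Q\in\cT}S_Qh(x_d)^2\Big)^{1/2}.
\]
We write $G_Q$ when $\cT$ consists of all dyadic subcubes of $Q$.

For fixed $s$, the function $G_Qh(\cdot,s)$ is dominated by the nontangential maximal function and the area integral of $h^s$ in the box $D_Q^s$. For solutions and $1<m<\infty$, both are bounded in $L^m$ of \emph{elliptic measure} by the $L^m$ norm of the boundary values. For the maximal function see \cite[Chapter 1]{Ke}. For the area integral this is the theorem of Dahlberg, Jerison and Kenig \cite{DJK}; see \cite{KKPT,AkHMT} for nonsymmetric operators.

Now let $h^s\ge0$ be a bounded solution of $\cL h^s=0$ in $\Sigma^s$, continuous up to the boundary. Since $(h^s)^m$ is a subsolution, these results combine with (F1) and (\ref{level}) to give
\begin{equation}\label{DJK}
\fint_{Q'}\big((G_Qh)^mk\big)(x',s)\,dx'\le C_m\,k_Q\int_{\partial\Sigma^s}P^s(X_Q^s,y)\,h^s(y)^m\,dy' .
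\end{equation}

We need to remove the weight from (\ref{DJK}). For $U$ this cannot be done by H\"older's inequality, since the boundary values of $U$ are only known to be in $L^{1+\delta}$.

\begin{lemma}\label{lem-U}
There is $p_1\in(1,2)$ such that $\|G_{Q_0}U\|_{L^{p_1}(Q_0)}\le C$ for every dyadic cube $Q_0$ of side $r_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-level} there is $N\ge1$ with $k_{2^jQ}\le2^{jN}k_Q$ and $1\le Cr_Q^{-N}k_Q$. Set
\[
\vartheta=\frac\delta{2(1+\delta)},\qquad p_1=1+\frac\vartheta{2N}.
\]
Apply H\"older's inequality to the three factors $kk_*$, $k^{p_1-1}$ and $1_E$. By (\ref{RH}),
\begin{equation}\label{thin}
\int_Ek^{p_1}k_*\le Ck_Q^{p_1}k_{*,Q}\,|Q|\,(|E|/|Q|)^\vartheta\qquad\text{for }E\subset Q .
\end{equation}

We first prove a weighted estimate on every dyadic cube. By (F2), (F3) and (\ref{level}),
\begin{align*}
\fint_{I_Q}\int_{\partial\Sigma^s}P_*^s(X_Q^s,y)\,(U^s)^{p_1}dy'ds
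&\le C\sum_{j=0}^J\frac{2^{-j}k_Q}{k_{2^jQ}\,k_{*,2^jQ}}\fint_{2^jQ'\times I_Q}k^{p_1}k_*\\
&\quad+Ck_Q\int_{I_Q}\int_{\partial\Sigma^s}e^{-c|X_Q^s-y|}|\nabla w^s|^{p_1}|\nabla w_*^s|\,dy'ds .
\end{align*}
In the $j$th term we use (\ref{thin}) for the subset $2^jQ'\times I_Q$ of $2^jQ$, whose relative measure is $2^{-j}$. In the last term we use (\ref{thin}), and its counterpart at the upper faces, on cubes of side $r_0$. The right-hand side is thus at most
\[
Ck_Q\Big(\sum_{j=0}^J2^{-j\vartheta}k_{2^jQ}^{p_1-1}+r_Q^\vartheta\Big)\le Ck_Q^{p_1}.
\]
Now (\ref{DJK}) for $\cL^*$ gives
\begin{equation}\label{locU}
\int_Q(G_QU)^{p_1}k_*\,dx\le Ck_Q^{p_1}k_{*,Q}|Q| .
\end{equation}

We remove the weight by a stopping time argument. The \emph{successors} of a dyadic cube $R$ are the maximal dyadic cubes $Q\subset R$ with $k_{*,Q}<c_1k_{*,R}$. By Jensen's inequality and (\ref{RH}) for $k_*$, their total measure is at most
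\[
(c_1k_{*,R})^\delta\int_Rk_*^{-\delta}\le Cc_1^\delta|R|\le|R|/2,
\]
once $c_1$ is fixed small. Let $\mathcal F$ consist of $Q_0$, its successors, their successors, and so on. For $R\in\mathcal F$, let $\cT(R)$ be the set of dyadic subcubes of $R$ which lie in no successor of $R$. These sets partition the dyadic subcubes of $Q_0$.

On the part of $R$ outside its successors, $k_*\ge c_1k_{*,R}$. On a successor $Q$, the function $G_{\cT(R)}U$ depends only on $x_d$. Also, by the maximality of $Q$ and Lemma \ref{lem-level}, we have $\fint_{Q'}k_*(x',s)\,dx'\ge ck_{*,R}$ for every $s\in I_Q$. Therefore
\[
\int_R(G_{\cT(R)}U)^{p_1}dx\le\frac C{k_{*,R}}\int_R(G_{\cT(R)}U)^{p_1}k_*\,dx\le Ck_R^{p_1}|R|,
\]
where we used (\ref{locU}). Let $\mathbf M$ be the dyadic maximal operator on $Q_0$. The sets obtained from the cubes $R\in\mathcal F$ by deleting their successors are disjoint, and have measure at least $|R|/2$. Since $p_1\le2$, we conclude that
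\[
\int_{Q_0}(G_{Q_0}U)^{p_1}\le C\sum_{R\in\mathcal F}k_R^{p_1}|R|\le C\int_{Q_0}(\mathbf Mk)^{p_1}\le C\int_{Q_0}k^{p_1}\le C . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem-V}
Let $B$ be a unit ball and $0\le\phi\in C_0^\infty(B)$. Let $V^s$ be the bounded solution of $\cL V^s=0$ in $\Sigma^s$ which equals $\phi$ on the lower face and $0$ on the upper face. For every $m\in(1,\infty)$ there is $q<\infty$ such that
\begin{equation}\label{Vest}
\|G_{Q_0}V\|_{L^m(Q_0)}\le Ce^{-c\dist(Q_0,B)}\|\phi\|_{L^q}
\end{equation}
for every dyadic cube $Q_0$ of side $r_0$. Here $q$, $c$ and $C$ depend only on $d$, $\lambda$ and $m$. The same holds if $G_{Q_0}V$ is formed at the upper faces.
\end{lemma}

\begin{proof}
Let $a=\delta/(1+\delta)$ and $q=m/a^2$. By (\ref{DJK}), (F3) for $\cL$, and (\ref{RH}),
\[
\int_{Q_0}(G_{Q_0}V)^{m/a}k\le Ce^{-c\dist(Q_0,B)}\int_B\phi^{m/a}k\le Ce^{-c\dist(Q_0,B)}\|\phi\|_{L^q}^{m/a}.
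\]
Since
\[
\int_{Q_0}(G_{Q_0}V)^m\le\Big(\int_{Q_0}(G_{Q_0}V)^{m/a}k\Big)^a\Big(\int_{Q_0}k^{-\delta}\Big)^{1-a},
\]
estimate (\ref{Vest}) follows from (\ref{RH}). At the upper faces, the weight $k$ on $Q_0$ is replaced by the flux through those faces, and the proof is the same.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-slab}]
{\bf Step 1: Reduction to a derivative.}
Mollify $A$, $\psi$ and $\widetilde\psi$. This preserves (\ref{ell}) and increases neither $M$ nor $\|\nabla\psi-\nabla\widetilde\psi\|_\infty$. After the slabs are flattened by the shear $x\mapsto(x',H(x))$, the mollified coefficients converge in $L^2_{\rm loc}$. So for each $s$ the solutions $w^s$ converge weakly in $H^1_{\rm loc}$, and the measures $\nu^s$ converge weakly with locally bounded mass. Hence the measures $k_\psi\,dx=\int\nu^s\,ds$ converge weakly. Estimates (\ref{slab1}) and (\ref{slab2}) pass to the limit, and disintegration gives $d\nu^s=k_\psi\,dx'$ for a.e.\ $s$. We may thus assume that $A$, $\nabla\psi$ and $\nabla\widetilde\psi$ are smooth with bounded derivatives. In this case
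\begin{equation}\label{kform}
k_\psi(x)=\nabla H(x)\cdot A^*\nabla w^s(x),\qquad s=H(x).
\end{equation}

The shear preserves Lebesgue measure and the densities $k_\psi$, and it changes $\lambda$ by a factor depending on $M$. So (\ref{slab1}) follows from Lemmas \ref{lem-level} and \ref{lem-weight}. For (\ref{slab2}) we integrate along the segment from $\psi$ to $\widetilde\psi$, applying a shear at each of its points. It then suffices to prove
\begin{equation}\label{goal}
\Big|\int\phi\,\dot k\,dx\Big|\le C\|\phi\|_{L^q},\qquad\text{where }\dot k=\frac d{d\kappa}\Big|_{\kappa=0}k_{\kappa\eta},
\end{equation}
for some $q<\infty$. Here $\eta=\eta(x')$ satisfies $|\nabla\eta|\le1$, and $\phi$ is as in Lemma \ref{lem-V}.

\medskip
{\bf Step 2: Hadamard's formula.}
Fix $x$ and let $s=x_d$. The slab which defines $k_{\kappa\eta}(x)$ is
\[
\{y:\ 0<y_d-s+\kappa(\eta(y')-\eta(x'))<1\}.
\]
After flattening, the coefficients depend smoothly on $\kappa$, with derivatives of polynomial growth in $y'$. By Schauder estimates and the exponential decay of the Green function, the same is true of the solution. Let $\dot w$ be its derivative at $\kappa=0$, in the original variables. Differentiating the boundary conditions and (\ref{kform}), we find that $\cL^*\dot w=0$ in $\Sigma^s$ and
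\begin{equation}\label{had}
\dot w=(\eta-\eta(x'))U^s\ \text{ on }\partial\Sigma^s,\qquad\dot k(x)=\big(\nabla\eta\cdot A^*\nabla w^s+e_d\cdot A^*\nabla\dot w\big)(x).
\end{equation}
Write $\dot w=(\eta-\eta(x'))U^s+z^s$. Then $z^s$ vanishes on $\partial\Sigma^s$ and solves
\[
\cL^*z^s=\dv(U^sA^*\nabla\eta)+\nabla\eta\cdot A^*\nabla U^s .
\]
In particular $z^s$ does not depend on $x'$. On $\{x_d=s\}$ we have
\[
\dot k=e_d\cdot(A+A^*)\nabla\eta\;U^s+e_d\cdot A^*\nabla z^s .
\]
We integrate the equation for $z^s$ against the function $V^s$ of Lemma \ref{lem-V}, which decays exponentially. This gives
\begin{equation}\label{ident}
\begin{aligned}
\int_{x_d=s}\phi\,\dot k\,dx'&=\int_{x_d=s}\phi\,U^s\,e_d\cdot A\nabla\eta\,dx'+\mathcal I(s),\\
\mathcal I(s)&=\int_{\Sigma^s}\big(V^sA\nabla\eta\cdot\nabla U^s-U^sA^*\nabla\eta\cdot\nabla V^s\big).
\end{aligned}
\end{equation}
The integral in $s$ of the first term is at most $C\int\phi k$, which is controlled by (\ref{RH}).

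\medskip
{\bf Step 3: Estimate for $\mathcal I$.}
Let $t=x_d-s$, and let $\zeta(t)$ be a cut-off function with $\zeta=1$ for $t\le r_0$ and $\zeta=0$ for $t\ge2r_0$. We split $\mathcal I=\mathcal I_1+\mathcal I_2+\mathcal I_3$ by inserting the factors $\zeta(t)$, $\zeta(1-t)$ and $1-\zeta(t)-\zeta(1-t)$. Below, $Q_0$ runs over the dyadic cubes of side $r_0$. By the Caccioppoli and Harnack inequalities,
\begin{equation}\label{mid}
\int_{r_0<t<1-r_0}\big(V^s|\nabla U^s|+U^s|\nabla V^s|\big)\le C\sum_{Q_0:\ s\in I_{Q_0}}N_{Q_0}U(s)\,N_{Q_0}V(s).
\end{equation}
This bounds $\mathcal I_3(s)$.

To estimate $\mathcal I_1(s)$ we use (\ref{bil}) twice. First we take $h=U^s$, $F=A\nabla\eta$ and $\varphi=\zeta V^s$. Then, for $\cL$, we take $h=V^s$, $F=A^*\nabla\eta$ and $\varphi=\zeta U^s$. The decay of $V^s$ and $\nabla V^s$ makes up for the lack of compact support. Note that the two fields $F$, and hence $\gamma$, do not depend on $s$. Up to a term bounded by (\ref{mid}), we find that $|\mathcal I_1(s)|$ is at most
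\begin{align*}
&C\int_{0<t\le2r_0}\big(t|\nabla U^s||\nabla V^s|+\gamma V^s|\nabla U^s|+\gamma U^s|\nabla V^s|\big)\\
&\qquad\le C\sum_{Q:\ s\in I_Q}|Q'|\,\big(S_QU\,S_QV+\gamma_Q\,N_QV\,S_QU+\gamma_Q\,N_QU\,S_QV\big)(s).
\end{align*}
Here the sum is over dyadic cubes, whose boxes $W_Q^s$ tile $\{0<t\le2r_0\}$, and $\gamma_Q^2=|Q|^{-1}\int_{5Q}\gamma_{r_Q}^2$.

Set $\Gamma(x)=(\sum_{Q\ni x}\gamma_Q^2)^{1/2}$. We have $\sum_{Q\subset R}\gamma_Q^2|Q|\le C|R|$ for every dyadic cube $R$. So the John--Nirenberg lemma gives $\|\Gamma\|_{L^m(Q_0)}\le C_m$ for all $m<\infty$. Integrating in $s$ and applying the Cauchy--Schwarz inequality to the sum over $Q\ni x$, we arrive at
\[
\int_\R\big(|\mathcal I_1|+|\mathcal I_3|\big)ds\le C\sum_{Q_0}\int_{Q_0}(1+\Gamma)\,G_{Q_0}U\,G_{Q_0}V\,dx .
\]
Choose $m$ with $1/p_1+2/m=1$. By H\"older's inequality and Lemmas \ref{lem-U} and \ref{lem-V}, the right-hand side is at most $C\|\phi\|_{L^q}$. The term $\mathcal I_2$ is handled in the same way at the upper faces. This proves (\ref{goal}).
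\end{proof}

\section{Regularity for Dirichlet problems in stationary media}

We return to the setting of Section 1. Surface measure is denoted by $dS$.

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
{\bf Step 1: Construction of $\rho_n$.}
Fix orthonormal coordinates. For $\xi\in\R^{d-1}$ with $|\xi|\le1$, let $n(\xi)=-(\xi,1)/\sqrt{1+|\xi|^2}$. For $T>0$ and the matrix $A(\tau_y\theta)$, consider the slabs $\{s<y_d+\xi\cdot y'<s+T\}$, with boundary values $0$ and $T$. Let $\nu^s_{\xi,T}$ be the flux measures. After the scaling $y=Tx$, Theorem \ref{thm-slab} provides their densities.

The construction commutes with translations, so these densities have the form $k_{\xi,T}(\tau_y\theta)$. For a.e.\ $\theta$ we have $d\nu^s_{\xi,T}=k_{\xi,T}(\tau_y\theta)\,dy'$ for a.e.\ $s$. By stationarity and Fubini's theorem, this holds almost surely for $s=0$. Taking expectations in (\ref{slab1}) and (\ref{slab2}), we obtain
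\begin{equation}\label{kT}
\E k_{\xi,T}\ge c,\qquad\|k_{\xi,T}\|_{L^p(\Theta)}\le C,\qquad\|k_{\xi,T}-k_{\widetilde\xi,T}\|_{L^p(\Theta)}\le C|\xi-\widetilde\xi|,
\end{equation}
uniformly in $T$. By a diagonal argument, every sequence $T\to\infty$ has a subsequence along which $k_{\xi,T}\rightharpoonup k_\xi$ in $L^p(\Theta)$ for all $\xi$. The limits satisfy (\ref{kT}). We set $\rho_{n(\xi)}=k_\xi/\E k_\xi$.

\medskip
{\bf Step 2: Convergence to the tail.}
Let $n=n(\xi)$ be ergodic. Let $\omega^y$ be the elliptic measure of $\cL_1$ in $\bH_n$, and let $\Delta_R=B(0,R)\cap\partial\bH_n$. Suppose that $\dist(y,\partial\bH_n)=R$ and $|y|\le KR$, and let $L\ge2K$. For all large $T$, the boundary Harnack principle shows that $d\nu^0_{\xi,T}=g\,d\omega^y$ on $\Delta_{LR}$, where $g\ge0$ satisfies
\begin{equation}\label{cone}
g(x)\le g(z)\exp\big(C_L(|x-z|/R)^\alpha\big)\qquad\text{for }x,z\in\Delta_{LR}.
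\end{equation}
The measures $g\,d\omega^y$ satisfying (\ref{cone}) form a convex cone. By the Arzel\`a--Ascoli theorem, this cone is closed in total variation.

By Mazur's lemma, suitable convex combinations of the $k_{\xi,T}$, with $T\to\infty$, converge to $k_\xi$ in $L^p(\Theta)$. Along a subsequence, their realizations converge almost surely in $L^1_{\rm loc}(\partial\bH_n)$. Hence, almost surely, the measure $\rho_n(\tau_x\theta)\,dS$ belongs to the cone for all $y$ and $L$ as above.

Let $\mu=\E[\rho_n\phi]$. By the ergodic theorem on the hyperplane $\partial\bH_n$, almost surely
\[
\rho_n(\tau_{Rx}\theta)\rightharpoonup1\quad\text{and}\quad\big(\rho_n(\phi-\mu)\big)(\tau_{Rx}\theta)\rightharpoonup0\qquad\text{as }R\to\infty,
\]
weakly in $L^1_{\rm loc}(\partial\bH_n)$. By the first limit and (\ref{cone}), for large $R$ we have
\[
d\omega^y=R^{1-d}\varphi_y(x/R)\,\rho_n(\tau_x\theta)\,dS\qquad\text{on }\Delta_{LR},
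\]
where the $\varphi_y$ stay in a bounded subset of $C^\alpha(\Delta_L)$. Such a set is precompact for uniform convergence. The second limit therefore gives
\[
\int_{\Delta_{LR}}(\phi(\tau_x\theta)-\mu)\,d\omega^y\to0 .
\]
The complement of $\Delta_{LR}$ has $\omega^y$-measure at most $C(K/L)^\alpha$. Letting $L\to\infty$, we conclude that $v(y)\to\mu$.

It follows that $\rho_n$ does not depend on the coordinates or on the subsequence when $n$ is ergodic. Since ergodic normals are dense, the same is true for all $n$. Thus (\ref{kT}) gives (\ref{main}) on the whole sphere. We have also shown that
\begin{equation}\label{weakk}
k_{\xi,T}/\E k_{\xi,T}\rightharpoonup\rho_{n(\xi)}\quad\text{in }L^p(\Theta)\quad\text{as }T\to\infty,
\end{equation}
for every $\xi$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Estimate (\ref{main2}) is immediate from (\ref{main}), so it remains to prove the convergence. Fix $z\in\Omega$, and let $\omega_\e^z$ be the elliptic measure of $\cL_\e$ in $\Omega$. Constants may now depend on $\Omega$ and $z$.

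\medskip
{\bf Step 1: Reduction to continuous data.}
Near a boundary point, $\Omega$ coincides in suitable coordinates with $\{x_d+\psi(x')>0\}$. There the boundary Harnack principle gives $\omega_\e^z\le C\nu^0$, where $\nu^s$ is formed with the matrix $A(\tau_{x/\e}\theta)$. Up to a vertical translation, the law of $\nu^s$ does not depend on $s$. So by (\ref{slab1}), $\omega_\e^z$ is almost surely absolutely continuous, and its density is bounded in $L^{q'}(\partial\Omega\times\Theta)$ for some $q\in[p',\infty)$, uniformly in $\e$. That is,
\begin{equation}\label{ann}
\E\int_{\partial\Omega}|g(x,\theta)|\,d\omega_\e^z\le C\|g\|_{L^q(\partial\Omega\times\Theta)} .
\end{equation}
The same bound holds for the elliptic measure of $\cL_0$. Hence both $\E|u_\e(z)|$ and $|u_0(z)|$ are at most $C\|f\|_{L^q}$. By linearity and density we may assume that $f(x,\theta)=g(x)\phi(\theta)$, where $g$ is continuous and $y\mapsto\phi(\tau_y\theta)$ is bounded and Lipschitz uniformly in $\theta$. We normalize so that $|g|,|\phi|\le1$.

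\medskip
{\bf Step 2: Blow-up at the boundary.}
Let $a\in(0,1)$. By Lusin's theorem there is a continuous $\widetilde f$, with $|\widetilde f|\le1$, which equals $\overline f$ outside a set of measure $a$. Let $\widetilde u_\e$ and $\widetilde u_0$ be the solutions for $\cL_\e$ and $\cL_0$ with data $\widetilde f$. Then $|\widetilde u_0(z)-u_0(z)|\le Ca^{1/q}$. Also $\widetilde u_\e(z)\to\widetilde u_0(z)$ almost surely, by the classical homogenization theorem \cite{JKO}. Put $h_\e=u_\e-\widetilde u_\e$.

For $R>1$, let $E_\e=E_\e(\theta)$ be the set of $x\in\partial\Omega$ such that $|h_\e(X)|>a$ for some $X\in B(x,2\e R)\cap\Omega$ with $\dist(X,\partial\Omega)=\e R$. If $X$ is at distance $\e R$ from $\partial\Omega$ and $|h_\e(X)|>a$, then $E_\e$ contains $B(X,2\e R)\cap\partial\Omega$, so $\omega_\e^X(E_\e)\ge c$. For small $\e$ the maximum principle thus gives $|h_\e(z)|\le a+C\omega_\e^z(E_\e)$. By (\ref{ann}),
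\begin{equation}\label{he}
\E|h_\e(z)|\le a+C\Big(\int_{\partial\Omega}\bP(x\in E_\e)\,dS\Big)^{1/q}.
\end{equation}

Suppose that $\partial\Omega$ has a tangent plane at $x$, that $n(x)$ is ergodic, and that $\widetilde f(x)=\overline f(x)$. Replace $\theta$ by $\tau_{-x/\e}\theta$, which does not change probabilities. Then $y\mapsto h_\e(x+\e y)$ solves $\cL_1h=0$ in $(\Omega-x)/\e$, with data
\[
g(x+\e y)\phi(\tau_y\theta)-\widetilde f(x+\e y).
\]
By the boundary H\"older estimate and the uniqueness of bounded solutions, it converges locally uniformly in $\bH_{n(x)}$ to $g(x)\big(v-\mu(n(x),\phi)\big)$. By Theorem \ref{thm1}, it follows that $\limsup_{\e\to0}\bP(x\in E_\e)\to0$ as $R\to\infty$. Letting $\e\to0$ and then $R\to\infty$ in (\ref{he}), we get
\[
\limsup_{\e\to0}\E|u_\e(z)-u_0(z)|\le a+Ca^{1/q}.
\]
Since $a$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
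{\bf Step 1: Reduction to the slabs.}
Choose coordinates in which the given ergodic normal is $n(0)=-e_d$, and write $\rho=\rho_{n(0)}$. Since $A$ is smooth, (\ref{kform}) defines $k_{\xi,T}(\theta)$ for every $\theta$. For fixed $T$ it is $C^1$ in $\xi$, uniformly in $\theta$. By (\ref{weakk}),
\[
\mu_T(\xi):=\E[k_{\xi,T}\phi]/\E k_{\xi,T}\to\mu(n(\xi),\phi).
\]
It suffices to show that $\nabla\mu_T(\xi)$ has a limit as $(\xi,T)\to(0,\infty)$. Indeed, $\mu(n(\cdot),\phi)$ is then strictly differentiable at $0$, and a function which is strictly differentiable everywhere is $C^1$. We treat the derivative in $\xi_1$.

Let $(\xi_j,T_j)\to(0,\infty)$. Denote by $k_j$ and $\dot k_j$ the values of $k_{\xi,T}$ and $\partial_{\xi_1}k_{\xi,T}$ at $(\xi_j,T_j)$. Fix $x=(x',0)$, let $x_j=(x',-\xi_j\cdot x')$, and set
\[
m_j=\frac{k_j\circ\tau_{x_j}}{k_j},\qquad c_j=\frac{\dot k_j}{k_j}\circ\tau_{x_j}-\frac{\dot k_j}{k_j}.
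\]

\medskip
{\bf Step 2: Convergence of $m_j$ and $c_j$.}
Shear the slab through the origin onto $\{0<y_d<T_j\}$. The new coefficients $A_j$ tend to $A(\tau_y\theta)$ in $C^\infty_{\rm loc}$. Let $w_j$ be the slab solution, normalized by $w_j(e_d)=1$. By Schauder estimates and the boundary Harnack principle, $w_j$ converges in $C^\infty_{\rm loc}$, up to the boundary, to the unique positive solution in the half-space which vanishes on the boundary and equals $1$ at $e_d$. So $m_j$ converges for every $\theta$ to a limit $m_x$ which does not depend on the sequence. By Hopf's lemma, $C_x^{-1}\le m_j\le C_x$.

Let $U_j$ and $Z_j$ solve the adjoint equation in the slab with boundary values $\partial_dw_j$ and $y_1\partial_dw_j$. By (\ref{had}) with $\eta(y')=y_1$,
\begin{equation}\label{quot}
\frac{\dot k_j}{k_j}\circ\tau_{x_j}=\frac{e_1\cdot A_j^*\nabla w_j+e_d\cdot A_j^*\nabla Z_j-(x\cdot e_1)\,e_d\cdot A_j^*\nabla U_j}{e_d\cdot A_j^*\nabla w_j}(x).
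\end{equation}
Let $R\gg1+|x|$ be dyadic. Split the data of $U_j$ and $Z_j$ by a smooth cut-off function equal to $1$ on $B(0,R)$. The solutions with compactly supported data converge in $C^1_{\rm loc}$, for every $\theta$, to limits which do not depend on the sequence.

Let $2^I\in(T_j/16,T_j/8]$. Split the remaining data into pieces supported in $\{2^i\le|y|<2^{i+1}\}$, for $R\le2^i<2^I$, and a last piece, with index $I$, supported in $\{|y|\ge2^I\}$. Let $U_{j,i}$ and $Z_{j,i}$ be the corresponding solutions. With $Y_i=2^{i-1}e_d$, and with $P_*$ the Poisson kernel of the slab, put
\[
\Xi_i=\frac{2^iU_j(Y_i)}{w_j(Y_i)}\quad(i<I),\qquad\Xi_I=\frac1{w_j(Y_I)}\int P_*(Y_I,y)\,(T_j+|y|)\,\partial_dw_j\,dy' .
\]
Apply the boundary Harnack principle in $B(0,2^i)$, treating the positive and negative parts of the data separately. On $B(0,1+|x|)$ it gives
\[
U_{j,i}/w_j\le C2^{-i}\,\Xi_i,\qquad\operatorname{osc}\,(Z_{j,i}/w_j)\le C_x2^{-i\alpha}\,\Xi_i .
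\]
The boundary values of these quotients are the quotients of conormal derivatives in (\ref{quot}). So the $i$th piece contributes at most $C_x2^{-i\alpha}\Xi_i$ to $|c_j|$.

By stationarity, $\E\,\Xi_i$ is unchanged if we average over the level of the slab. After scaling, (\ref{Uav}), (\ref{level}) and Harnack's inequality give $\E\,\Xi_i\le C$ for $i<I$. Likewise, (F3) and (\ref{RH}) give $\E\,\Xi_I\le C$. Thus the remaining data contribute at most $C_xR^{-\alpha}$ to $c_j$ in $L^1(\Theta)$, uniformly in $j$. It follows that $c_j$ converges in probability to a limit $c_x$ which does not depend on the sequence.

\medskip
{\bf Step 3: Uniqueness of the derivative.}
By (\ref{kT}) and (\ref{weakk}), $k_j/\E k_j\rightharpoonup\rho$, and along a subsequence $\dot k_j/\E k_j\rightharpoonup g$ in $L^p(\Theta)$. We pass to the limit in the identities
\[
k_j\circ\tau_{x_j}=m_jk_j,\qquad m_j^{-1}\,\dot k_j\circ\tau_{x_j}-\dot k_j=c_jk_j,
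\]
using Egorov's theorem and the strong continuity of the action on $L^{p'}(\Theta)$. This gives
\[
\rho\circ\tau_x=m_x\rho,\qquad m_x^{-1}\,g\circ\tau_x-g=c_x\rho\qquad\text{for every }x=(x',0).
\]
Since $n(0)$ is ergodic, the first identity shows that $\rho>0$ almost surely. If $\widetilde g$ is the limit along another sequence, the two identities show that $(g-\widetilde g)/\rho$ is invariant under all these $\tau_x$, and hence constant. So $g-\rho\,\E g$ does not depend on the sequence. Since
\[
\partial_{\xi_1}\mu_{T_j}(\xi_j)\to\E[(g-\rho\,\E g)\phi],
\]
the proof is complete.
\end{proof}

\begin{remark}\label{corner}
Differentiability can fail at a non-ergodic normal. Let $\Theta=\T^2$ and $A=a(y_2)I$, with $a$ smooth, positive, periodic and nonconstant. Let $\overline a$ be its harmonic mean, and let $\phi(y_2)$ be the periodic function of mean zero with $a(1+\phi')=\overline a$. Take $n$ close to $-e_2$, with $n_1\ne0$. Then (\ref{HP}) is periodic along the boundary, with period $1/|n_1|$.

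The function $-y\cdot n-n_2(\phi-v)$ is a solution which vanishes on $\partial\bH_n$. Its inward flux is $n_1^2a+n_2^2\overline a-n_2\,a\,n\cdot\nabla v$. As in \cite{MV,Pr}, Green's identity over one period gives the tail of $v$ as
\[
\frac{n_1^2\,\E[a\phi]-n_2\,\mathcal E_n}{n_1^2\,\E a+n_2^2\,\overline a},
\]
where $\mathcal E_n$ is the energy $\int a|\nabla v|^2$ per unit length of boundary. By the Dirichlet principle, $\mathcal E_n$ is comparable to the same quantity for the Laplacian, which is a positive constant times $|n_1|$. Hence $\mu(n,\phi)\approx|n_1|$ near $-e_2$, first for irrational $n$ and then, by continuity, for all $n$. So $\mu(\cdot,\phi)$ is not differentiable at $-e_2$.
\end{remark}

\end{document}
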